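\documentclass[fleqn]{article}
\usepackage{amssymb,amsmath,theorem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\medskip\noindent{\bf Proof. }}{\hfill$\square$\medskip}
\newenvironment{proof*}[1]{\medskip\noindent{\bf Proof of #1.}}{\hfill$\square$\medskip}

\def\chr{{\sf chr}}\def\E{{\sf E}}\def\P{{\sf P}}
\def\Var{{\sf Var}}\def\Cov{{\sf Cov}}\def\Ent{{\sf Ent}}
\def\EE{{\cal E}}\def\eps{\varepsilon}\def\one{{\mathbf 1}}
\def\inn{{\rm in}}\def\out{{\rm out}}\def\dv{{\rm div}\,}
\def\la{\langle}\def\ra{\rangle}

\title{Left convergence and the number of colorings\\ of graphs with bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Borgs, Chayes, Kahn and Lov\'asz proved that along a left-convergent
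sequence of graphs with degrees at most $D$, the normalized logarithm
of the number of $q$-colorings converges if $q>2D$. They suggested
that $q\ge D+1$ should be enough. We prove an asymptotic form of this
conjecture: for every $\eps>0$ and all large $D$, it is enough that
$q\ge(1+\eps)D$, with no assumption on cycles. The constant $1$ is
best possible. For $q\ge D+1$ we prove a sharp bound on the expected
size of Kempe chains in every graph, and deduce the conjecture itself
when the limit graph has finite blocks.

In physical terms, the ground state entropy of the Potts
antiferromagnet is a local quantity almost up to the phase transition
on the tree. The proofs rest on an inequality for three independent
sets and on the Glauber dynamics.
\end{abstract}

\section{Introduction}

A sequence $(G_n)$ of graphs with degrees at most $D$ is
{\it left-convergent} \cite{BSch} if, for every $r$, the distribution
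of the $r$-neighborhood of a random node converges. Borgs, Chayes,
Kahn and Lov\'asz \cite{BCKL} showed that this local information
determines the exponential growth rate of the number of homomorphisms
from $G_n$ into any sufficiently dense target. The basic target is
$K_q$, for which one is counting proper $q$-colorings. Their theorem
covers $q>2D$, and they proposed \cite[Remark 1]{BCKL} that the right
condition is $q\ge D+1$.

When the girth tends to infinity, this follows from Jonasson's
uniqueness theorem for trees \cite{Jon,BG,BCKL}. For general graphs,
the known methods lose a constant factor. This is the case for the
approach through chromatic roots \cite{AH}, and also for couplings,
which give spatial mixing when $q\ge1.809D$ and $D$ is large
\cite{CV,CFGZZ}. Recent work on sampling gives a spectral gap for the
Glauber dynamics with about $1.7408D$ colors \cite{LO}, and then with
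about $(1+1/e)D$ colors \cite{Yang}.

We prove (Theorem \ref{THM:MAIN}) that left-convergence implies
convergence of the normalized logarithm of the number of $q$-colorings
whenever $q\ge(1+\eps)D$ and $D\ge D_0(\eps)$. Moreover, the
$r$-neighborhoods determine this quantity up to an error exponentially
small in $r$. We do not settle the conjecture for $q=D+1$ in general.
At that threshold we prove that Kempe chains are on average no larger
than on the regular tree (Theorem \ref{THM:KEMPE}), and that the
conjecture holds if the limit has finite blocks (Theorem
\ref{THM:BLOCKS}).

Our starting point is the observation of Yang \cite{Yang} that each
color class, under a suitable conditioning, follows a hard-core model.
He bounds its activities by their worst possible value, which leads to
the constant $1+1/e$. We instead compare two samples of this model with
a third independent set, supplied by one of the other colors. An average
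color occurs at most $(D+1)/q$ times in a closed neighborhood, and Lemma
\ref{LEM:THREE} turns the inequality $(D+1)/q<1$ into a bound on
correlations.

\section{Preliminaries}

Graphs are simple and have degrees at most $D$; they are finite, except
for the limits in Section \ref{SEC:EXACT}. We write $|G|$ for the
number of nodes, $N(v)$ and $N[v]$ for the open and closed
neighborhoods of $v$, and $B(v,r)$ for the rooted ball of radius $r$.
For a set $Z$ of nodes, put $n_x(Z)=|N[x]\cap Z|$.

A {\it coloring} is a proper coloring with colors from $[q]$, where
$q\ge D+1$. The number of colorings is $\chr(G)$. For a coloring
$\sigma$, let $A_v(\sigma)$ be the set of colors absent from $N(v)$.
For $c\in A_v(\sigma)$, let $\sigma^{v,c}$ be obtained by recoloring
$v$ with $c$.

\subsection{Local convergence and the cavity formula}

For a rooted $r$-ball $U$, let $\rho(G,U)$ be the fraction of nodes $v$
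with $B(v,r)\cong U$. Left-convergence means that $\rho(G_n,U)$
converges for all $r$ and $U$.

Put $\Psi(G,v)=\chr(G)/\chr(G-v)$. For a uniform coloring $\sigma$ of
$G$,
\begin{equation}\label{EQ:PSI}
1/\Psi(G,v)=\E\bigl(1/|A_v(\sigma)|\bigr)\in[1/q,1].
\end{equation}
Let $G_t$ be the random induced subgraph containing each node
independently with probability $t$, and let $G_{t,v}$ be $G_t$
conditioned to contain $v$. As in \cite{BCKL}, give the nodes
independent uniform labels in $[0,1]$ and insert them in increasing
order. This yields
\begin{equation}\label{EQ:CAVITY}
\ln\chr(G)=\sum_v\int_0^1\E\ln\Psi(G_{t,v},v)\,dt .
\end{equation}

\subsection{Glauber dynamics}

A {\it pinning} is a proper coloring of some of the nodes; the other
nodes are {\it free}. Let $\mu$ be the uniform distribution on the
colorings extending a given pinning. For free $v$, let $P_v$ be the
conditional expectation given all colors except $\sigma_v$. In
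$L^2(\mu)$ put
\[
Q_v=I-P_v,\qquad L=\sum_{v\ {\rm free}}Q_v,\qquad \EE(f,g)=\la f,Lg\ra .
\]
The {\it Glauber dynamics} is the Markov process with generator $-L$.
It is irreducible if $q\ge D+2$. We write
\[
\EE(f)=\EE(f,f)=\sum_v\|Q_vf\|^2
=\frac12\sum_v\E\,\frac1{|A_v|}\sum_{c\in A_v}
\bigl(f(\sigma)-f(\sigma^{v,c})\bigr)^2 .
\]

We need the following case of the main theorem of Chen, Liu and Vigoda
\cite{CLV}. Here $\Ent f=\E(f\ln f)-\E f\ln\E f$.

\begin{theorem}\label{THM:CLV}
Let $D\ge3$ and $q\ge D+2$. Suppose that under every pinning of $G$,
\[
\Var\sum_v g_v(\sigma_v)\le K_0\sum_v\Var\, g_v(\sigma_v)
\]
for all functions $g_v:[q]\to{\mathbb R}$. Then the uniform
distribution on the colorings of $G$ satisfies
$\Ent f\le C_1\EE(f,\ln f)$ for all $f>0$, where $C_1$ depends only on
$q$, $D$ and $K_0$.
\end{theorem}

In the terminology of \cite{CLV}, the hypothesis implies
$K_0$-spectral independence. Their other two assumptions hold
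automatically: the dynamics is irreducible under every pinning, and
every positive one-node marginal is at least $q^{-D-1}$.

\subsection{Three independent sets}

Let $X,Y,Z$ be independent sets of $G$, not necessarily disjoint. We
call their elements {\it points}; a node lying in two of the sets gives
two different points. Points from different sets {\it conflict} if
their nodes are equal or adjacent. A {\it chain} of $(X,Y)$ is a
component of the conflict graph on the points of $X$ and $Y$. To
{\it switch} a chain is to move each of its points to the other set,
which again gives two independent sets. For two color classes, these
are the usual Kempe chains.

Fix a node $o\in X\triangle Y$, and let $K$ be the chain of $(X,Y)$
containing it. A chain $C$ of $(X,Z)$ is called
\begin{itemize}
\item {\it inner}, if it contains a point of $K$, and none of its
$Z$-points conflicts with a $Y$-point of $K$;
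\item {\it outer}, if it contains no point of $K$, and one of its
$Z$-points conflicts with a $Y$-point of $K$.
\end{itemize}
Given $s\in[1,\infty]$ and $\theta\in[0,1]^{V(G)}$, define the weight
\[
\psi(C)=\Bigl(1-\frac{|C|}{s}\Bigr)_+\prod_{z\in C\cap Z}\theta_z .
\]
Let $\inn$ and $\out$ be the total weights of the inner and of the
outer chains. Let $\inn^*$ and $\out^*$ be the same quantities after
$K$ is switched. Finally, put $e(K,Z)=\sum_{x\in K}n_x(Z)$.

\begin{lemma}\label{LEM:THREE}
{\rm (a)} We have $\out+\out^*\le e(K,Z)$, and
\[
(\inn-\out)+(\inn^*-\out^*)\ge(1-1/s)|K|-e(K,Z).
\]
{\rm (b)} Switch an inner chain $C$ that does not contain the point $o$
of $K$, obtaining $(X',Z')$. Then $o\in X'\triangle Y$, and $C$ is an
outer chain for $(X',Y,Z')$.
\end{lemma}

\begin{proof}
(a) Call the chains of $(X\setminus K,Z)$ {\it pieces}. They do not
change when $K$ is switched, and $e(K,Z)$ counts the conflicts between
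$K$ and the pieces. Call a piece {\it one-sided} if it conflicts with
exactly one of $K\cap X$ and $K\cap Y$. The outer chains in either of
the two states are precisely the one-sided pieces that are attached to
$K$ in the other state. This gives the first inequality. It also shows
that the left side of the second equals
\begin{equation}\label{EQ:BRACKET}
\sum_C\Bigl(\one(C\text{ inner})\,\psi(C)
-\sum_{P\subseteq C\text{ one-sided}}\psi(P)\Bigr),
\end{equation}
where $C$ runs over the chains of $(X,Z)$ meeting $K$, in both states.

Suppose that $C$ consists of $j$ points of $K$ and $l$ pieces, joined
by $e_C$ conflicts. Since $C$ is connected, $e_C\ge j+l-1$. If $C$ is
not inner, then at most $l-1$ of its pieces are one-sided, so its term
in \eqref{EQ:BRACKET} is at least $1-l$. If $C$ is inner, we use
\[
1-\psi(C)\le j/s+\sum_{P\subseteq C}(1-\psi(P)).
\]
This is clear when $\theta$ is $0$-$1$ valued, and both sides are
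affine in each $\theta_z$. In either case the term of $C$ is at least
$1-l-j/s\ge(1-1/s)j-e_C$. Summing over $C$ proves (a).

(b) The $Z$-points of $C$ do not conflict with $K\cap Y$. Hence
$o\in X'\triangle Y$, and the new chain $K'$ of $o$ is the component of
$o$ in $K\setminus C$. Since $K$ is connected, some point of $C\cap K$
conflicts with a $Y$-point of $K'$. This point now belongs to $Z'$.
\end{proof}

\subsection{The hard-core model}\label{SEC:HC}

Given activities $\lambda_v\ge0$, let $\nu_\lambda$ be the distribution
on independent sets $I$ with weights
$\lambda^I=\prod_{v\in I}\lambda_v$. Throughout this subsection
$\Lambda\ge1$ and the integer $M\ge1$ are constants, $D$ is large in
terms of them, and
\[
\lambda_v\le\Lambda/(D+1),\qquad R=\lceil\ln^2D\rceil .
\]

Call a set $W$ of nodes {\it $M$-tame} (for $\lambda$) if the following
holds. For every $0\le\lambda'\le\lambda$ vanishing outside $W$, and
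every $o$ with $\lambda'_o>0$, the laws
$\nu_{\lambda'}(\,\cdot\mid o\in I)$ and
$\nu_{\lambda'}(\,\cdot\mid o\notin I)$ have a coupling with at most
$M$ disagreements in expectation. A node $v$ is {\it good} if $B(v,R)$
is $M$-tame, and {\it bad} otherwise. The recursive coupling in the
next proof follows \cite{CLMM,CFGZZ}.

\begin{lemma}\label{LEM:GOOD}
The set of good nodes is $(2M+2)$-tame.
\end{lemma}

\begin{proof}
Suppose that the two conditional laws have been coupled on $B(o,r)$,
with configurations $\xi,\xi'$ on the sphere of radius $r$. Pass from
$\xi$ to $\xi'$ through $\xi\cap\xi'$, one node $u$ at a time. Each
step changes the law outside the ball from $u\notin I$ to $u\in I$, or
conversely, in a model with smaller activities. So the coupling can be
completed by composing $|\xi\triangle\xi'|$ couplings of the kind in
the definition of tameness. We call this {\it restarting at radius
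$r$}.

First let $W$ be $M$-tame. Let $d(r)$ be the supremum, over $\lambda'$
and $o$, of the least possible expected number of disagreements at
distance at least $r$ from $o$. In a coupling with at most $M$ expected
disagreements, one of the spheres of radii $1,\dots,2M$ carries at most
$1/2$ of a disagreement in expectation. Restarting there gives
$d(r)\le d(r-2M)/2$ for $r>2M$. Hence $d(r)\le2M\,2^{-r/(2M)}$.

Now let $o$ be good, and let $\lambda'\le\lambda$ be supported on
$B(o,R)$. Multiply the activities on a subset $T$ of the sphere of
radius $R$ by $t\in[0,1]$. For $x\in B(o,4M)$, the probability
$p(t)=\P(x\in I)$ satisfies
\[
|t\,p'(t)|=\Bigl|\sum_{u\in T}\Cov(\one_{x\in I},\one_{u\in I})\Bigr|
\le d(R-4M),\qquad |p(t)-p(0)|\le tD^R .
\]
Splitting $[0,1]$ at $D^{-2R}$, we obtain
\[
|p(1)-p(0)|\le D^{-R}+2R\ln D\cdot d(R-4M),
\]
which is smaller than any fixed negative power of $D$. The estimate
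remains true after any conditioning inside $B(o,4M)$. Reveal the nodes
of that ball one at a time. It follows that deleting $T$ changes the
law on $B(o,4M)$, given the state of $o$, by $o(D^{-4M-1})$ in total
variation.

Finally, let $\lambda'$ be supported on the good nodes. Conditioning on
the configuration outside $B(o,R)$ amounts to truncating $\lambda'$ to
this ball and deleting such a set $T$. So the two conditional laws can
be coupled on $B(o,4M)$ with at most $M+1$ expected disagreements. One
of the spheres of radii $1,\dots,4M$ then carries at most $1/2$ of a
disagreement, and we restart there. The best constant $M^*$ of tameness
of the good set is finite, and we have shown that
$M^*\le M+1+M^*/2$.
\end{proof}

Call $v$ {\it open} for $I$ if $\lambda_v>0$ and
$N[v]\cap I=\emptyset$. A {\it field} $y$ assigns a number $y_v(I)$ to
each $I$ and each open $v$. An example is the gradient
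$\nabla_vF(I)=F(I+v)-F(I)$ of a function $F$. Put
\begin{align*}
\la y,y'\ra&=\E\sum_{v\text{ open}}\lambda_vy_v(I)y'_v(I)
=\E\sum_{v\in I}y_v(I-v)y'_v(I-v),\\
\dv y(I)&=\sum_{v\in I}y_v(I-v)-\sum_{v\text{ open}}\lambda_vy_v(I).
\end{align*}
Then $\la\nabla F,y\ra=\E(F\,\dv y)$. The next lemma is a case of the
field dynamics argument of \cite{CFYZ,CE}.

\begin{lemma}\label{LEM:HCGAP}
If the support of $\lambda$ is $M$-tame, then
$\Var F\le2(2\Lambda)^M\|\nabla F\|^2$.
\end{lemma}

\begin{proof}
Give the elements of $I$ independent uniform times in $[0,1]$, and let
$S_t$ consist of those with time at most $t$. Given $S_t$, the set
$I\setminus S_t$ follows the hard-core model with activities
$(1-t)\lambda$ off $N[S_t]$. Let $p_v$ be its marginals, and let $c_v$
be the conditional covariance of $F$ and $\one_{v\in I}$.

By tameness, the row of $v$ in the covariance matrix of the indicators
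has absolute sum at most $Mp_v$. Cauchy--Schwarz, applied to $F$ and
$\sum_v(c_v/p_v)\one_{v\in I}$, therefore gives
$\sum_vc_v^2/p_v\le M\Var(F\mid S_t)$. The node $v$ enters $S_t$ at
rate $p_v/(1-t)$, and then $\E(F\mid S_t)$ jumps by $c_v/p_v$. Thus
$\phi(t)=\E\Var(F\mid S_t)$ satisfies $\phi'\ge-M\phi/(1-t)$, and so
$\phi(t)\ge(1-t)^M\Var F$.

Take $1-t=1/(2\Lambda)$. Now the activities in each closed neighborhood
sum to at most $1/2$. Consider the process in which occupied nodes die
at rate $1$ and open nodes are born at a rate equal to their activity.
In its natural coupling, a single disagreement disappears at rate at
least $1$, and creates new ones at rate at most $1/2$. So its spectral
gap is at least $1/2$, which gives $\phi(t)\le2\|\nabla F\|^2$.
\end{proof}

\begin{lemma}\label{LEM:PAIR}
Let $B$ be the set of bad nodes. For every function $F$ and field $y$,
\[
|\la\nabla F,y\ra|\le C\,\|\nabla F\|\,
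\bigl(\|\dv y\|+\|y\one_B\|\bigr),
\]
where $C$ depends only on $M$ and $\Lambda$, and $y\one_B$ retains the
components $v\in B$.
\end{lemma}

\begin{proof}
Put $F_0=\E(F\mid I\cap B)$. By Lemmas \ref{LEM:GOOD} and
\ref{LEM:HCGAP}, the model conditioned on $I\cap B$ satisfies a
Poincar\'e inequality with a constant $K_1=K_1(M,\Lambda)$. In
particular $\|F-F_0\|^2\le K_1\|\nabla F\|^2$. Since
\[
\la\nabla F,y\ra=\E\bigl((F-F_0)\,\dv y\bigr)+\la\nabla F_0,y\one_B\ra,
\]
it suffices to show that $\|\nabla F_0\|=O(\|\nabla F\|)$.

Condition on $I\cap B=J$. For $v\in B\setminus N[J]$ with
$\lambda_v>0$, let $O_v$ be the event that $v$ is open, and let
$c_v=\Cov(F,\one_{O_v})$. Then $\P(O_v)\ge e^{-\Lambda}$, and
\[
\nabla_vF_0=\E(\nabla_vF\mid O_v)+c_v/\P(O_v).
\]
The first term is handled by Jensen's inequality. For the second, put
$\Phi=\sum_v\lambda_vc_v\one_{O_v}$. Then
\[
\Var\,\Phi\le K_1\sum_{u\notin B}\lambda_u
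\Bigl(\sum_{v\in N(u)}\lambda_v|c_v|\Bigr)^2
\le K_1\Lambda^2\sum_v\lambda_vc_v^2 .
\]
Since $\sum_v\lambda_vc_v^2=\Cov(F,\Phi)$, this sum is at most
$K_1\Lambda^2\Var F$. Averaging over $J$, we get
$\|\nabla F_0\|^2\le(2+2e^\Lambda K_1^2\Lambda^2)\|\nabla F\|^2$.
\end{proof}

\section{Left-convergence determines the number of colorings}

Our main theorem is as follows.

\begin{theorem}\label{THM:MAIN}
For every $\eps>0$ there is a $D_0$ such that the following holds for
$D\ge D_0$ and $q\ge(1+\eps)D$. If $(G_n)$ is a left-convergent
sequence of graphs with degrees at most $D$, then
$\ln\chr(G_n)/|G_n|$ converges.

More precisely, there are constants $C,c>0$ depending only on $q$ and
$D$, and for every $r\ge1$ there are numbers $X_U$ indexed by the
$r$-balls, such that every graph $G$ with degrees at most $D$ satisfies
\begin{equation}\label{EQ:MAIN}
\Bigl|\frac{\ln\chr(G)}{|G|}-\sum_U\rho(G,U)X_U\Bigr|\le Ce^{-cr}.
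\end{equation}
\end{theorem}

We derive it from the following inequality, proved in Section
\ref{SEC:GAP}.

\begin{theorem}\label{THM:GAP}
For every $\eps>0$ there are $D_0$ and $K_0$ such that if $D\ge D_0$
and $q\ge(1+\eps)D$, then $\Var f\le K_0\EE(f)$ for every graph with
degrees at most $D$, every pinning, and every $f$.
\end{theorem}

The plan is to approximate the ratios in \eqref{EQ:CAVITY} by running
the dynamics for a bounded time. Montanari and Ren \cite{MR} use the
Langevin dynamics in a similar way for Ising models.

\begin{proof*}{Theorem \ref{THM:MAIN}}
For $f=\sum_vg_v(\sigma_v)$ we have
$\EE(f)\le\sum_v\Var\,g_v(\sigma_v)$. So by Theorem \ref{THM:GAP},
Theorem \ref{THM:CLV} applies to every $G$ with the same $C_1$. Put
$n=|G|$.

Let each node ring once at a uniform time in $[-1,0]$, and then at the
times of a Poisson process of rate $1$, all independently. Each ring
carries a uniformly random ordering of $[q]$. Initially no node is
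colored. When a node rings, it takes the first color in the ordering
that is absent from its neighbors. At time $0$ we have a coloring, and
from then on the process is the Glauber dynamics. Let $\mu_T$ be its
law at time $T$. Relative entropy with respect to $\mu$ is initially at
most $n\ln q$, so Theorem \ref{THM:CLV} gives
\[
H(\mu_T\,|\,\mu)\le e^{-T/C_1}\,n\ln q .
\]

Consider $F=\sum_v\pm1/|A_v|$, with any choice of signs. Recoloring one
node changes $F$ by at most $D$. Hence for $t>0$,
\[
\Ent\,e^{tF}\le C_1\EE(e^{tF},tF)\le C_1nD^2t^2\,\E e^{tF}.
\]
Integrating this inequality (Herbst's argument) gives
$\ln\E e^{t(F-\E F)}\le C_1nD^2t^2$. By the variational formula for
relative entropy,
\[
\E_{\mu_T}F-\E_\mu F\le H(\mu_T\,|\,\mu)/t+C_1nD^2t .
\]
Optimizing over $t$ and the signs, we get
\begin{equation}\label{EQ:CLOSE}
\sum_v\Bigl|\E_{\mu_T}\frac1{|A_v|}-\frac1{\Psi(G,v)}\Bigr|
\le2D\sqrt{C_1\ln q}\;e^{-T/(2C_1)}\,n .
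\end{equation}

Take $T=r/(10D)$. Let $p_r(G,v)$ be the expectation of $1/|A_v|$ at
time $T$ when the process is run on the graph $B(v,r)$ alone. Use the
same rings and orderings in $B(v,r)$ and in $G$. A node at distance
less than $r$ from $v$ can first disagree only when it rings and one of
its neighbors already disagrees. So a disagreement in $N(v)$ requires a
path of $r$ distinct nodes, starting in $N(v)$, that ring at decreasing
times in $[-1,T]$. For $r\ge10D$ this has probability at most
$D^r(T+1)^r/r!\le(e/5)^r$. With \eqref{EQ:PSI} and \eqref{EQ:CLOSE},
this gives
\[
\sum_v\bigl|\ln\Psi(G,v)+\ln p_r(G,v)\bigr|\le Ce^{-cr}|G|
\]
for suitable $C,c>0$ and all $G$ and $r$.

Apply this to $G_t$, take expectations, and divide by $t$. Since
$\E|G_t|=t|G|$, formula \eqref{EQ:CAVITY} yields \eqref{EQ:MAIN} with
\[
X_U=-\int_0^1\E\ln p_r(U_{t,o},o)\,dt ,
\]
where $o$ is the root of $U$. For each $r$, the sum in \eqref{EQ:MAIN}
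converges along a left-convergent sequence. So $\ln\chr(G_n)/|G_n|$ is
a Cauchy sequence.
\end{proof*}

\begin{remark}
The limit equals $\lim_{r\to\infty}\sum_U\rho(U)X_U$, where
$\rho(U)=\lim_n\rho(G_n,U)$. This describes it in terms of the limit
object alone, as asked in \cite[Section 5]{BCKL}. It also follows that
$\ln\chr(G)/|G|$ can be estimated within $\delta$, with high
probability, from $O(\delta^{-2})$ random balls of radius
$O(\ln(1/\delta))$.
\end{remark}

\begin{remark}
The factor $1+\eps$ cannot be replaced by a constant less than $1$. The
expected number of colorings of a random $D$-regular graph on $n$ nodes
is at most $(q(1-1/q)^{D/2})^ne^{o(n)}$; see \cite{KPW}. For even $q$
with $4\le q<D$, the results of \cite{GSV} show that a random
$D$-regular bipartite graph typically has exponentially more colorings
than this. Both converge locally to the $D$-regular tree, so
interlacing them gives a counterexample.
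\end{remark}

\section{The Poincar\'e inequality}\label{SEC:GAP}

We may assume $\eps\le1$ and, increasing $D$ if necessary, $q\le3D$.
Asymptotic notation refers to $D\to\infty$, and is uniform in
everything except $\eps$. Put
\[
k=q-D,\qquad\Lambda=2/\eps,\qquad\delta=\eps/20,\qquad
s=\lceil1/\delta\rceil,\qquad M=\lceil2/\delta\rceil .
\]
Then $|A_v|\ge k\ge\eps D$ and $(D+1)/q\le1-7\delta$. Splitting the
pinned nodes and deleting duplicates, we may assume that each pinned
node is a leaf attached to a free node, and that the pinned neighbors
of a node have different colors.

\subsection{Splitting the dynamics by colors}

For free $v$ and $a\in A_v(\sigma)$, put
$z_{v,a}(\sigma)=f(\sigma^{v,a})-P_vf(\sigma)$. This does not depend on
$\sigma_v$. Define
\[
Q_{v,a}f(\sigma)=\begin{cases}
z_{v,a}(\sigma)&\text{if }\sigma_v=a,\\
-z_{v,a}(\sigma)/(|A_v|-1)&\text{if }\sigma_v\ne a,\ a\in A_v,\\
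0&\text{if }a\notin A_v,
\end{cases}
\qquad L_a=\sum_vQ_{v,a}.
\]
Given the other colors, $Q_{v,a}$ is the orthogonal projection onto the
centered indicator of $\sigma_v=a$. Moreover,
$\sum_aQ_{v,a}=\frac{|A_v|}{|A_v|-1}Q_v$. These projections appear in
\cite{LO}, and the following lemma is a variant of the local comparison
in \cite{Yang}.

\begin{lemma}\label{LEM:SPLIT}
If $Lf=\gamma f$ with $0<\gamma\le1$ and $\EE(f)=1$, then
\[
\sum_v\EE(Q_vf)=O(1),\qquad \sum_a\|L_af\|^2\le\gamma+O(1/D).
\]
\end{lemma}

\begin{proof}
Put $w_v=\|Q_vf\|^2$, $H_{uv}=\|Q_uQ_vf\|^2$ and
$T_{uv}=\sum_a\la Q_{u,a}f,Q_{v,a}f\ra$. If $u\ne v$ are nonadjacent,
then the projections at $u$ commute with those at $v$, and
$T_{uv}\le\sum_{a,b}\|Q_{u,a}Q_{v,b}f\|^2$. Thus, for such pairs and
also for $u=v$,
\begin{equation}\label{EQ:NONADJ}
\la Q_uf,Q_vf\ra=H_{uv},\qquad T_{uv}\le(1+O(1/k))H_{uv}.
\end{equation}
We claim that for adjacent $u,v$,
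\begin{equation}\label{EQ:ADJ}
\begin{aligned}
\la Q_uf,Q_vf\ra&=T_{uv}+\tfrac12(H_{uv}+H_{vu})+O(k^{-2})(w_u+w_v),\\
T_{uv}&=O(k^{-1})(w_u+w_v).
\end{aligned}
\end{equation}
Granting this, we sum over ordered pairs and get
\[
\gamma=\|Lf\|^2=\sum_{u,v}H_{uv}+\sum_{u\sim v}T_{uv}+O(1/D),
\qquad\sum_{u\sim v}T_{uv}=O(1).
\]
Hence $\sum_v\EE(Q_vf)=\sum_{u,v}H_{uv}=O(1)$. The second assertion
follows from \eqref{EQ:NONADJ}, since
$\sum_a\|L_af\|^2=\sum_{u,v}T_{uv}$.

To prove \eqref{EQ:ADJ}, condition on all colors except those of $u$
and $v$. Then $(\sigma_u,\sigma_v)$ is uniform on the pairs
$(i,j)\in S_u\times S_v$ with $i\ne j$, where $|S_u|,|S_v|>k$. Let
$n_0$ be the number of these pairs. Suppose that $\alpha(i)$ and
$\beta(j)$ have mean zero, and write $|\cdot|_2$ for the unweighted
Euclidean norm. Then $k|\alpha|_2^2\le n_0\|\alpha\|^2$, and
\[
\Bigl|\sum_i\alpha(i)\Bigr|
=\frac1{|S_v|}\Bigl|\sum_{i\in S_u\cap S_v}\alpha(i)\Bigr|
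\le\frac{|\alpha|_2}{\sqrt k}.
\]
The same holds for $\beta$. Consequently,
\begin{equation}\label{EQ:AB}
\la\alpha,\beta\ra=-\frac1{n_0}\sum_{a\in S_u\cap S_v}\alpha(a)\beta(a)
+O(k^{-2})\|\alpha\|\|\beta\|,
\qquad|\la\alpha,\beta\ra|\le\frac2k\|\alpha\|\|\beta\| .
\end{equation}
So $\|P_uP_v\|\le2/k$ on functions of mean zero. It follows that
$\Var f=O(w_u+w_v)$, and that
\[
\|(Q_uQ_v-Q_vQ_u)f\|^2=\|(P_uP_v-P_vP_u)f\|^2=O(k^{-2})(w_u+w_v).
\]
Now take $g=Q_uf$, $h=Q_vf$, $\alpha=P_vg$ and $\beta=P_uh$. Since
$g\perp\beta$ and $h\perp\alpha$,
\[
\la g,h\ra=\la Q_vg,Q_uh\ra-\la\alpha,\beta\ra
=\tfrac12(H_{uv}+H_{vu})-\la\alpha,\beta\ra+O(k^{-2})(w_u+w_v).
\]
On the other hand, setting $g(a,a)=h(a,a)=0$, we have
\[
T_{uv}=\frac1{n_0}\sum_{a\in S_u\cap S_v}\ \sum_{i\ne j}
\frac{g(a,j)\,h(i,a)}{(|A_u|-1)(|A_v|-1)} .
\]
Replace the denominator by $|S_u||S_v|$, and include the terms $i=j$.
By Cauchy--Schwarz, each of these changes costs
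$O(k^{-2})\|g\|\|h\|$. Summing over $i$ and $j$ then gives
$n_0^{-1}\sum_a\alpha(a)\beta(a)$, up to an error of the same order. By
\eqref{EQ:AB}, $T_{uv}=-\la\alpha,\beta\ra+O(k^{-2})(w_u+w_v)$, and
\eqref{EQ:ADJ} follows.
\end{proof}

\subsection{The hard-core model of one color}

We recall the construction of \cite{Yang}. Fix a color $a$, let
$\sigma$ have law $\mu$, and let $I$ be the set of free nodes of color
$a$. Recolor each $v\in I$ independently with a uniform color from
$A_v(\sigma)\setminus\{a\}$. The resulting coloring $\eta$ is called a
{\it background} of $\sigma$. Put
\[
\lambda_v(\eta)=1/|A_v(\eta)\setminus\{a\}|
\]
if $v$ is free and has no pinned neighbor of color $a$, and
$\lambda_v(\eta)=0$ otherwise. The probability of $(\eta,I)$ is
proportional to $\lambda(\eta)^I$. So given $\eta$, the set $I$ has law
$\nu_{\lambda(\eta)}$. These activities satisfy the assumption of
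Section \ref{SEC:HC}.

Let $\chi_v(\sigma)=1$ if $v$ is bad for $\lambda(\eta)$ for some color
$a$ and some background $\eta$ of $\sigma$, and let $\chi_v(\sigma)=0$
otherwise. The main step is to show that a function of bounded energy
cannot concentrate on this event.

\begin{lemma}\label{LEM:RARE}
For every free node $v$ and every function $g$,
\[
\E(g^2\chi_v)\le o(1)\bigl(\|g\|^2+\EE(g)\bigr).
\]
\end{lemma}

\subsection{Bad nodes are rare}

Here we prove Lemma \ref{LEM:RARE}. Assume that $\|g\|^2+\EE(g)=1$. Let
$W$ be the set of free nodes in $B(v,R)$, so that
$\ln|W|=O(\ln^3D)$. Put
\[
m=\lceil\ln^4D\rceil,\qquad\ell=\lceil\ln^{12}D\rceil .
\]

\subsubsection{Crowded colorings}

Let $n_{x,c}$ be the number of free neighbors of $x$ with color $c$.
Call $\sigma$ {\it crowded} if $n_{x,c}>m$ for some $x\in W$ and some
$c$. Under the dynamics, $n=n_{x,c}$ increases at rate at most
$\Lambda$ and decreases at rate at least $n(1-1/k)$. Distinguishing the
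cases $n\ge m/4$ and $n<m/4$, we get
\[
L\,2^n\ge(n/3-\Lambda)2^n\ge\frac m{13}\,2^n-(\Lambda+m)2^{m/4}.
\]
So $\Phi=1+\sum_{x\in W}\sum_c2^{n_{x,c}-m/2}$ satisfies
$L\Phi\ge\frac m{13}(\Phi-1)-o(1)$. Also, $\Phi\ge2$ on crowded
colorings. Since
\[
\Bigl(\frac{g^2}{\Phi}-\frac{g'^2}{\Phi'}\Bigr)(\Phi-\Phi')\le(g-g')^2
\]
for all real $g,g'$ and positive $\Phi,\Phi'$, we have
$\E(g^2L\Phi/\Phi)\le\EE(g)$. Therefore
\begin{equation}\label{EQ:CROWD}
\E(g^2\one_{\rm crowded})=O(1/m)=o(1).
\end{equation}

\subsubsection{Hiding several colors}

Choose distinct colors $b=(b_1,\dots,b_\ell)$ uniformly at random, and
put $\sigma^0=\sigma$. For $j=1,\dots,\ell$, let $Z_j$ be the class of
color $b_j$ in $\sigma^{j-1}$, including its pinned nodes. Obtain
$\sigma^j$ by recoloring each free $x\in Z_j$ independently with a
uniform color from $A_x(\sigma^{j-1})\setminus\{b_1,\dots,b_j\}$. Put
\[
\tau=\sigma^\ell,\qquad\omega=(b,\tau,Z_1,\dots,Z_\ell),\qquad
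\kappa_x=1/|A_x(\tau)| .
\]
We recover every $\sigma^j$ from $\omega$ by overwriting in reverse
order, and we write $g(\omega)$ for $g(\sigma)$.

Given $(b,\tau)$, each $Z_j$ can be any independent set whose pinned
nodes are exactly those of color $b_j$, with no constraint between
different $j$. The probability of $\omega$ is proportional to
\begin{equation}\label{EQ:OMEGA}
\prod_j\ \prod_{x\in Z_j\text{ free}}
\bigl|A_x(\sigma^j)\setminus\{b_1,\dots,b_j\}\bigr|^{-1}.
\end{equation}
Call $\sum_jn_x(Z_j)$ the {\it load} of $x$. Suppose that a free node
$x$ has load at most $2\ell$ and can be added to $Z_j$, and denote the
result by $\omega+x$. The addition introduces one new factor
$(1+O(\ell/D))\kappa_x$ in \eqref{EQ:OMEGA}. It changes at most $2\ell$
other factors, each by a factor $1+O(1/D)$. Hence
\begin{equation}\label{EQ:RATIO}
\P(\omega+x)=(1+o(1))\,\kappa_x\,\P(\omega).
\end{equation}

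Call $\omega$ {\it sparse} if every $x\in W$ has load at most
$(1-5\delta)\ell$. Suppose that $\sigma$ is not crowded, and fix
$x\in W$. Each color occurs at most $m+1$ times in $N[x]$, and the
average over all colors is at most $1-7\delta$. By Hoeffding's
inequality for sampling without replacement, at most $(1-6\delta)\ell$
nodes of $N[x]$ initially have colors in $b$, except with probability
$\exp(-2\delta^2\ell/(m+1)^2)$.

Any further load comes from recolorings in $N[x]$ that land in $b$.
Each recoloring does so with conditional probability at most
$\ell/(k-\ell)\le D^{-1/2}$. If $\delta\ell$ of them land in $b$, then
this already happens among the first $2\ell$ recolorings in $N[x]$. The
probability of that is at most $4^\ell D^{-\delta\ell/2}$. A union
bound over $W$, together with \eqref{EQ:CROWD}, gives
\begin{equation}\label{EQ:SPARSE}
\E(g^2\one_{\rm not\ sparse})=o(1).
\end{equation}

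Put $\hat\kappa=(1+D^{-1/2})\kappa$ on $W$, and $\hat\kappa=0$
elsewhere. Call $\tau$ {\it wild} if $W$ is not $M$-tame for
$\hat\kappa$. If $\sigma$ is not crowded and $\omega$ is sparse, then
every background $\eta$ of $\sigma$, for any color $a$, satisfies
\[
|A_x(\eta)\setminus\{a\}|\ge|A_x(\tau)|-\ell-m-1\qquad(x\in W).
\]
Thus $\lambda(\eta)\le\hat\kappa$ on $W$. So if in addition
$\chi_v(\sigma)=1$, then $\tau$ is wild. It remains to prove that
\begin{equation}\label{EQ:GOAL}
\E(g^2\one_{\rm sparse}\one_{\rm wild})=o(1).
\end{equation}

Define the following conditional expectations given $(b,\tau)$:
\begin{align*}
\alpha_0&=\E(g^2\one_{\rm sparse}\mid b,\tau),\qquad
\alpha_1=\E(g^2\one_{\rm not\ sparse}\mid b,\tau),\\
\alpha_2&=\frac1\ell\sum_j\E\Bigl(\sum_{x\in Z_j\text{ free}}
\bigl(g(\omega)-g(\omega-x)\bigr)^2\Bigm|b,\tau\Bigr),
\end{align*}
where $\omega-x$ is obtained by removing $x$ from $Z_j$. This removal
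changes $\sigma$ only if $\sigma_x=b_j$, and then it recolors $x$ with
$\sigma^j_x$. Given $\sigma$ and $b$, any particular value of
$\sigma_x^j$ has probability at most $1/(k-\ell)=O(1/|A_x(\sigma)|)$.
Since $b_j$ is uniform and independent of $\sigma$, we get
$\E\alpha_2=O(\EE(g)/q)=O(1/D)$. Also, $\E\alpha_1=o(1)$ by
\eqref{EQ:SPARSE}. As $\ell^s=o(D)$, the bound \eqref{EQ:GOAL} will
follow once we show that
\begin{equation}\label{EQ:KEY}
\alpha_0=O(\alpha_1+\ell^s\alpha_2)\qquad\text{whenever $\tau$ is wild.}
\end{equation}

\subsubsection{Comparison with a third set}

Fix $(b,\tau)$ with $\tau$ wild. From now on all probabilities are
conditional on this pair. Choose $\lambda'\le\hat\kappa$ and a node $o$
witnessing that $W$ is not $M$-tame. Let $(X,Y)$ be two independent
samples from $\nu_{\lambda'}$ conditioned on $o\in X\triangle Y$, taken
independently of $\omega$. Denote their joint law by $\pi$.

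Switching the chain $K$ of $o$ preserves $\pi$. As in disagreement
percolation \cite{vdB}, it couples the two conditional laws at $o$ with
$|K|$ disagreements. Therefore
\[
\bar K:=\E|K|>M\ge2/\delta .
\]

Choose $j\in[\ell]$ uniformly. Apply Lemma \ref{LEM:THREE} with
$Z=Z_j$, with $\theta_z=\lambda'_z/\hat\kappa_z$ on $W$, and with
$\theta_z=0$ elsewhere. Put
\[
{\cal I}=\E(g^2\one_{\rm sparse}\cdot\inn),\qquad
{\cal O}=\E(g^2\one_{\rm sparse}\cdot\out).
\]
For sparse $\omega$, the average of $e(K,Z_j)$ over $j$ is at most
$(1-5\delta)|K|$. Since $1/s\le\delta$, part (a) of the lemma gives
\begin{equation}\label{EQ:LOWER}
{\cal I}-{\cal O}\ge2\delta\bar K\alpha_0,\qquad
2{\cal O}\le\bar K\alpha_0 .
\end{equation}

Next we bound ${\cal I}$ from above. The inner chain containing the
point $o$ of $K$, if there is one, contributes at most $\alpha_0$.
Every other inner chain $C$ of positive weight has fewer than $s$
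points, all in $W$. Switch it, obtaining $(X',Y,\omega')$ and a chain
$C'$. This map is injective, and $C'$ is outer by part (b). By
\eqref{EQ:RATIO} and the choice of $\theta$,
\[
\pi(X,Y)\,\P(\omega)\,\psi(C)
=(1+o(1))\,\pi(X',Y)\,\P(\omega')\,\psi(C').
\]
All loads of $\omega'$ on $W$ are at most $2\ell$. For such $\omega'$,
the number of outer chains, averaged over $j$, is at most $2|K|$. Using
\[
g(\omega)^2\le(1+\delta)g(\omega')^2
+(1+1/\delta)\bigl(g(\omega)-g(\omega')\bigr)^2,
\]
and separating sparse from non-sparse $\omega'$, we obtain
\begin{equation}\label{EQ:UPPER}
{\cal I}\le\alpha_0+(1+2\delta)({\cal O}+2\bar K\alpha_1)
+(1+1/\delta)\Delta .
\end{equation}
Here $\Delta$ is the expectation of
$\one_{\rm sparse}\sum_C(g(\omega)-g(\omega'))^2$, the sum being over
the chains that we switched. Together, \eqref{EQ:LOWER} and
\eqref{EQ:UPPER} give
\[
\delta\bar K\alpha_0\le\alpha_0+O(\bar K\alpha_1+\Delta).
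\]
Since $\bar K>2/\delta$, it follows that $\alpha_0=O(\alpha_1+\Delta)$.

It remains to show that $\Delta=O(\ell^s\alpha_2)$. Fix $j$. Let $I$
and $J$ be the sets of $X$-points and of $Z$-points of $C$. We may
assume that they are disjoint, since otherwise $\omega'=\omega$. Write
$\omega=\omega_0+J$ and $\omega'=\omega_0+I$. As $o\notin I$, we have
$\pi(I\subseteq X)\le\hat\kappa^I=O(\kappa^I)$. By \eqref{EQ:RATIO} and
the symmetry between $I$ and $J$, the contribution of $j$ is at most a
constant times
\[
\sum_{\omega_0,I,J}\P(\omega_0)\,\kappa^I\kappa^J
\bigl(g(\omega_0+J)-g(\omega_0)\bigr)^2 .
\]
In this sum $\omega_0$ is sparse, $I$ and $J$ are disjoint, each of
them can be added to $Z_j$, and $I\cup J$ is a connected subset of $W$
with fewer than $s$ nodes.

Add the nodes of $J$ one at a time. The square is then at most $s$
times a sum of terms $(g(\omega_1)-g(\omega_1-x))^2$, where
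$\omega_1=\omega_0+J_1$ and $x\in J_1\subseteq J$. Moreover,
$\P(\omega_0)\kappa^{J_1}=O(\P(\omega_1))$. Given $\omega_1$ and $x$,
we must sum $\kappa^I\kappa^{J\setminus J_1}$ over the choices of
$J_1,J,I$. Give each $u\in W$ the weight
$\one(u\in Z_j(\omega_1))+2\kappa_u$. The neighbors of a node of $W$
have total weight at most $3\ell$. Growing the connected set $I\cup J$
from $x$ one neighbor at a time, we see that the sum is at most
$(3s\ell)^s$. Averaging over $j$ gives $\Delta=O(\ell^s\alpha_2)$. This
proves \eqref{EQ:KEY}, and with it Lemma \ref{LEM:RARE}.
\hfill$\square$

\subsection{Proof of Theorem \ref{THM:GAP}}

Since the dynamics is irreducible, it suffices to bound the least
positive eigenvalue $\gamma$ of $L$ from below. Assume $\gamma\le1$,
and let $f$ be a corresponding eigenfunction with $\EE(f)=1$.

For a color $a$ and a background $\eta$, let $\sigma(\eta,I)$ be
obtained from $\eta$ by giving color $a$ to $I$. In the hard-core model
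with activities $\lambda(\eta)$, define
\[
F(I)=f(\sigma(\eta,I)),\qquad y_v(I)=z_{v,a}(\sigma(\eta,I)).
\]
A free node $v$ is open exactly when $\sigma_v\ne a$ and
$a\in A_v(\sigma)$, and then $\lambda_v(\eta)=1/(|A_v(\sigma)|-1)$.
Hence $\dv y=L_af$.

For $v\in I$ we have $y_v(I-v)=Q_vf(\sigma)$ and
$\nabla_vF(I-v)=f(\sigma)-f(\sigma^{v,\eta_v})$. Given $\sigma$, the
color $\eta_v$ is uniform on $A_v\setminus\{a\}$. So with
$c_v=|A_v|/(|A_v|-1)$,
\begin{align*}
\sum_a\E_\eta\la\nabla F,y\ra&=\sum_v\E\bigl(c_v(Q_vf)^2\bigr)\ge1,\\
\sum_a\E_\eta\|\nabla F\|^2&=2\sum_v\E\bigl(c_v(Q_vf)^2\bigr)\le3 .
\end{align*}
Let $B$ be the set of bad nodes for $\lambda(\eta)$. Lemma
\ref{LEM:RARE} with $g=Q_vf$, followed by Lemma \ref{LEM:SPLIT}, gives
\[
\sum_a\E_\eta\|y\one_B\|^2\le\sum_v\E\bigl((Q_vf)^2\chi_v\bigr)
\le o(1)\sum_v\bigl(\|Q_vf\|^2+\EE(Q_vf)\bigr)=o(1).
\]
Now apply Lemma \ref{LEM:PAIR} for each $a$ and $\eta$, and use
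Cauchy--Schwarz and Lemma \ref{LEM:SPLIT}. We get
\[
1\le\sqrt3\,C\Bigl(\sqrt{\gamma+O(1/D)}+o(1)\Bigr),
\]
where $C$ depends only on $\eps$. Thus $\gamma\ge1/(4C^2)$ for large
$D$.\hfill$\square$

\section{Colorings with $D+1$ colors}\label{SEC:EXACT}

When the three sets in Lemma \ref{LEM:THREE} are themselves color
classes, no approximation is needed. In this section $D$ is arbitrary.

\begin{theorem}\label{THM:KEMPE}
Let $q\ge D+1$, let $o$ be a node of $G$, and let $a\ne b$ be colors.
In a uniform coloring conditioned on $\sigma_o=a$, the Kempe chain $K$
of $o$ in the colors $a,b$ satisfies
\[
\E|K|\le\frac q{q-D}.
\]
\end{theorem}

The right side is the exact value on the infinite $D$-regular tree,
with each child colored uniformly among the colors different from that
of its parent.

\begin{proof}
By symmetry we may condition on $\sigma_o\in\{a,b\}$ instead. Let
$X,Y,Z_c$ be the classes of $a$, $b$ and a third color $c$. Apply Lemma
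\ref{LEM:THREE} with $s=\infty$ and $\theta\equiv1$. Switches preserve
the uniform distribution, so part (b) gives
$\E(\inn-\out)\le\P(o\in X)=1/2$. By part (a),
\[
\E\bigl(|K|-e(K,Z_c)\bigr)\le1 .
\]
Since $K$ is connected, $\sum_ce(K,Z_c)\le D|K|-2(|K|-1)$. Summing over
the $q-2$ choices of $c$ gives $(q-D)\E|K|-2\le q-2$.
\end{proof}

A left-convergent sequence has as its limit a random connected rooted
graph \cite{BSch}. The {\it blocks} of this graph are its bridges and
its maximal $2$-connected subgraphs.

\begin{theorem}\label{THM:BLOCKS}
Let $q\ge D+1$, and let $(G_n)$ be a left-convergent sequence whose
limit almost surely has only finite blocks. Then $\ln\chr(G_n)/|G_n|$
converges.
\end{theorem}

\begin{proof}
For fixed $t$ and a uniform node $v$, the rooted graphs
$((G_n)_{t,v},v)$ converge locally in distribution, and their limit
again has finite blocks. By \eqref{EQ:CAVITY}, Skorokhod's
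representation theorem and bounded convergence, it suffices to prove
the following. If finite rooted graphs $(H_n,v)$ converge locally to
$(H,v)$, and the union $B$ of the blocks of $H$ at $v$ is finite, then
$\Psi(H_n,v)\to\Psi(B,v)$. (If $v$ is isolated, take $B=\{v\}$.)

For large $n$ we regard $B$ as a subgraph of $H_n$, and put
$H_n'=H_n-E(B)$. The nodes of $B$ lie in different components of
$H-E(B)$, so their mutual distances in $H_n'$ tend to infinity. By
Theorem \ref{THM:KEMPE}, with probability $1-o(1)$ no Kempe chain in a
uniform coloring of $H_n'$ contains two nodes of $B$. Switching such
chains shows that two assignments of colors to $B$ that differ at one
node have probabilities differing by $o(1)$. So the colors on $B$ are
asymptotically independent and uniform. As $v$ is isolated in $H_n'$,
\[
\frac{\chr(H_n)}{\chr(H_n')}\to\frac{\chr(B)}{q^{|B|}},\qquad
\frac{\chr(H_n-v)}{\chr(H_n')}\to\frac{\chr(B-v)}{q^{|B|}} .
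\]
Dividing these completes the proof.
\end{proof}

\begin{remark}
The case in which every block is an edge is the large girth result of
\cite{BG,BCKL}, obtained here without Jonasson's theorem.
\end{remark}

\section{Further questions}

{\bf The remaining colors.} The conjecture of \cite{BCKL} is not
settled here for general graphs with $D+1\le q\le(1+o(1))D$, nor for
small $D$. Theorem \ref{THM:KEMPE} excludes long-range order among the
colors throughout this range. It says nothing about observables that
are invariant under permutations of the colors. It does suggest a
precise question: if every Kempe chain $K$ is switched at rate $1/|K|$,
is the spectral gap at least $q-D$, under every pinning?

\medskip

{\bf Other targets.} Let $H$ be a node-transitive graph on $q$ nodes in
which each node is nonadjacent to $d$ nodes, counting itself. Is
$q\ge(1+\eps)dD$ enough for convergence when $D$ is large? Theorem
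\ref{THM:MAIN} covers $H=K_q$, where $d=1$.

\medskip

{\bf Chromatic roots.} For much larger $q$, the limit is an analytic
function of $q$ \cite{AH}. Our proof uses that $q$ is an integer. Do
the chromatic roots stay uniformly away from the real half-line
$q\ge(1+\eps)D$?

\begin{thebibliography}{99}

\bibitem{AH} M.~Ab\'ert and T.~Hubai, Benjamini--Schramm convergence
and the distribution of chromatic roots for sparse graphs,
{\it Combinatorica} {\bf 35} (2015).

\bibitem{BG} A.~Bandyopadhyay and D.~Gamarnik, Counting without
sampling: asymptotics of the log-partition function for certain
statistical physics models, {\it Random Struct. Alg.} {\bf 33} (2008).

\bibitem{BSch} I.~Benjamini and O.~Schramm, Recurrence of
distributional limits of finite planar graphs, {\it Electron. J.
Probab.} {\bf 6} (2001).

\bibitem{vdB} J.~van den Berg, A uniqueness condition for Gibbs
measures, with application to the 2-dimensional Ising antiferromagnet,
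{\it Comm. Math. Phys.} {\bf 152} (1993).

\bibitem{BCKL} C.~Borgs, J.~Chayes, J.~Kahn and L.~Lov\'asz, Left and
right convergence of graphs with bounded degree, {\it Random Struct.
Alg.} {\bf 42} (2013); arXiv:1002.0115.

\bibitem{CV} C.~Carlson and E.~Vigoda, Flip dynamics for sampling
colorings: improving $(11/6-\eps)$ using a simple metric, SODA 2025.

\bibitem{CFGZZ} X.~Chen, W.~Feng, H.~Guo, X.~Zhang and Z.~Zou,
Deterministic counting from coupling independence, FOCS 2025.

\bibitem{CFYZ} X.~Chen, W.~Feng, Y.~Yin and X.~Zhang, Rapid mixing of
Glauber dynamics via spectral independence for all degrees, FOCS 2021.

\bibitem{CE} Y.~Chen and R.~Eldan, Localization schemes: a framework
for proving mixing bounds for Markov chains, FOCS 2022.

\bibitem{CLMM} Z.~Chen, K.~Liu, N.~Mani and A.~Moitra, Strong spatial
mixing for colorings on trees and its algorithmic applications, FOCS
2023.

\bibitem{CLV} Z.~Chen, K.~Liu and E.~Vigoda, Optimal mixing of Glauber
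dynamics: entropy factorization via high-dimensional expansion, STOC
2021; arXiv:2011.02075.

\bibitem{GSV} A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda,
Inapproximability for antiferromagnetic spin systems in the tree
nonuniqueness region, {\it J. ACM} {\bf 62} (2015).

\bibitem{Jon} J.~Jonasson, Uniqueness of uniform random colorings of
regular trees, {\it Statist. Probab. Lett.} {\bf 57} (2002).

\bibitem{KPW} G.~Kemkes, X.~P\'erez-Gim\'enez and N.~Wormald, On the
chromatic number of random $d$-regular graphs, {\it Adv. Math.}
{\bf 223} (2010).

\bibitem{LO} A.~Li and S.~Oveis Gharan, Local-to-global theorems based
on cones with applications to graph coloring, arXiv:2610.37721.

\bibitem{MR} A.~Montanari and M.~Ren, Free energy of Ising models under
a spectral condition, arXiv:2608.06500.

\bibitem{Yang} X.~Yang, Glauber dynamics for sampling colorings: rapid
mixing above $(1+1/e)\Delta$ via hidden hard-core models,
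arXiv:2611.04699.

\end{thebibliography}
\end{document}
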